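\documentclass[reqno,11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\numberwithin{prop}{section}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sfb}{\mathsf b}
\newcommand{\ii}{\mathrm i}

\begin{document}

\title[Optimal delocalization on random covers]{Optimal delocalization of eigenfunctions on random covers of hyperbolic surfaces}
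\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_n$ be a uniformly random degree $n$ cover of a compact hyperbolic surface. We prove that, with high probability, every $L^2$-normalized Laplace eigenfunction on $X_n$ with eigenvalue $\lambda$ is bounded by $((2+\lambda)\log n)^An^{-1/2}$, where $A$ is an absolute constant. For bounded eigenvalues this is optimal up to the logarithm and confirms a conjecture of Kim and Tao. We also prove a Weyl law in windows of length $(\log n)^A/n$, and a polylogarithmic bound on multiplicities. The proof uses a resampling of the cover along pairs of closed geodesics.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected orientable hyperbolic surface of genus $\mathsf g\ge2$, and let $X_n$ be the degree $n$ cover given by a uniformly random homomorphism $\pi_1(X)\to S_n$. Write $\Delta u_j=\lambda_ju_j$ for the eigenfunctions of the non-negative Laplacian on $X_n$. Since $X_n$ has area $4\pi(\mathsf g-1)n$, we always have $\|u_j\|_{L^\infty}\gtrsim n^{-1/2}\|u_j\|_{L^2}$.

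Kim and Tao \cite[Theorem 1]{KT} proved that, with probability at least $1-n^{-1/10}$,
\begin{equation}\label{eq:KT}
\|u_j\|_{L^\infty(X_n)}\le C\Lambda^{\frac14+\varepsilon}n^{-\alpha}\|u_j\|_{L^2(X_n)}\qquad\text{whenever }\Lambda\ge\max(\lambda_j,\tfrac14),
\end{equation}
for a small exponent $\alpha=\alpha(\mathsf g,\varepsilon)>0$. They conjectured that the true exponent is $\frac12-\varepsilon$, in analogy with the bound $(\log n)^Cn^{-1/2}$ of Huang and Yau \cite{HY} for random regular graphs. We prove the analogue of the Huang--Yau bound.

\begin{thm}\label{thm:fn}
There is an absolute constant $A$ with the following property. For every $X$ and all $n\ge n_0(X)$, with probability at least $1-n^{-1/3}$, every eigenfunction on $X_n$ satisfies
\begin{equation}\label{eq:main}
\|u_j\|_{L^\infty(X_n)}\le\frac{\big((2+\lambda_j)\log n\big)^A}{\sqrt n}\,\|u_j\|_{L^2(X_n)}.
\end{equation}
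\end{thm}

No part of the spectrum is excluded; in particular, \eqref{eq:main} covers the edge $\frac14$ and the eigenvalues below it. It gives \eqref{eq:KT} with $\alpha=\frac12-\varepsilon$ for all $\Lambda\le n^{\varepsilon/(2A)}$. Interpolating with H\"ormander's bound $C\Lambda^{1/4}$ \cite{Ho}, which is uniform over covers, it also gives \eqref{eq:KT} for all $\Lambda$, with $\alpha=\varepsilon/(4A)$ independent of the genus. The power of $\lambda_j$ in \eqref{eq:main} is not optimal. We do not obtain the exponents $\frac14+\varepsilon$ and $\frac12-\varepsilon$ simultaneously when $\Lambda$ is a large power of $n$.

The same argument counts eigenvalues in very short windows.

\begin{thm}\label{thm:val}
There is an absolute constant $A$ such that, for $n\ge n_0(X)$ and with probability at least $1-n^{-1/3}$, every integer $N\ge\log n$ and every interval $I\subset[0,N]$ satisfy
\[
\#\{j:\lambda_j\in I\}=(\mathsf g-1)n\int_I\tanh\Big(\pi\sqrt{(\lambda-\tfrac14)_+}\Big)\,d\lambda+O_X\Big(\frac{n|I|}N+N^A\Big).
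\]
\end{thm}

Thus bounded eigenvalues have multiplicity $O((\log n)^A)$, compared with $O(n^{1-\alpha})$ in \cite[Theorem 2]{KT}. Taking $N$ to be a small power of $n$ gives a Weyl law with a power saving independent of the genus.

\subsection{A local law for the resolvent}
Both theorems follow from a pointwise description of the kernel $G(x,y)$ of $(\Delta-z)^{-1}$ on $X_n$. Let $g(d)$ be the corresponding kernel on $\bbH$, as a function of the distance.

\begin{thm}\label{thm:local}
There are absolute constants $A,B$ such that, for $n\ge n_0(X)$, the following holds with probability at least $1-n^{-1/3}$. For all integers $N\in[\log n,n^{1/A}]$, all $z$ with $0\le\re z\le N$ and $N^A/n\le\im z\le1$, and all $x\ne y$ in $X_n$,
\[
\Big|G(x,y)-\sum_\alpha g(\operatorname{length}\alpha)\Big|\le\frac1N,
\]
where $\alpha$ runs over the geodesic arcs from $x$ to $y$ of length at most $B\log N$.
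\end{thm}

\subsection{Previous work}\leavevmode

\noindent\emph{Random surfaces.} For Weil--Petersson surfaces, logarithmic gains in the genus were obtained by Gilmore, Le Masson, Sahlsten and Thomas \cite{GLMST} for sup norms, and by Monk \cite{Mo} for eigenvalue counts. For random covers, Magee and Puder \cite{MP} computed the fixed point statistics. Near optimal spectral gaps are due to Magee, Puder and van Handel \cite{MPvH}, with a polynomial rate by Hide, Macera and Thomas \cite{HMT}. These last two papers and \cite{KT} use the polynomial method of \cite{CGTvH}, which resolves the spectrum to a scale $n^{-c}$ with $c$ small. We use that method only for the coarse geometric input in Proposition~\ref{prop:cover}.

\noindent\emph{Random graphs.} Local laws at the optimal scale were proved for regular graphs by Bauerschmidt, Knowles and Yau \cite{BKY} and, in fixed degree, in \cite{BHY,HY}. Huang and Xu \cite{HX} recently treated random lifts of a fixed graph. We take our overall strategy from these works: resample far from a given point, control the new interactions by the Ward identity, and decrease $\im z$ gradually. Their resampling exchanges endpoints of edges. This does not preserve the relation in a surface group, so their results do not apply to $X_n$.

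\subsection{Proof idea}
Suppose a closed geodesic of $X$ has two disjoint simple closed lifts to a cover. Cutting along both and regluing crosswise produces another cover, and doing so twice returns the first. This \emph{switching} therefore preserves the uniform measure. We use geodesics of length about $(\log n)^3$. There are so many of them that one lift can be prescribed to follow a given geodesic for some time, while the other is at an almost uniformly random place.

Let $K$ be the difference between $G$ and its contribution from short arcs, and suppose $|K|\le\delta$. We write $K(x,y)$ as an average of fluxes through the geodesics tangent to a large circle around $x$. A switching along such a geodesic hardly changes $K(x,y)$, but it replaces what lies behind the geodesic by a distant part of the surface. Double counting then bounds $K(x,y)$ with overwhelming probability.

The outcome is that $K$ only couples equal directions at infinity. If $z=s(1-s)$, this forces $K(x,x)$ to be an approximate eigenfunction with eigenvalue $2s(1-2s)$. This number is away from the nonzero spectrum, so $K(x,x)$ is close to a constant $\kappa$, and $\kappa$ is small unless $s$ is near $\frac12$. There a second order computation gives $\kappa(\kappa-\kappa_0)\approx0$ with $\kappa_0\asymp s-\frac12$. In both cases the bound $\delta$ improves.

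\subsection{Structure of the paper}
\begin{itemize}
\item In \S\ref{s:prelim}, we collect facts on covers and on $\bbH$, and define $K$.
\item In \S\ref{s:thms}, we prove the three theorems assuming Proposition~\ref{prop:improve}.
\item In \S\ref{s:switch}, we construct the switchings, and in \S\ref{s:improve} we prove Proposition~\ref{prop:improve}.
\item In \S\ref{s:cover}, we prove the geometric input, Proposition~\ref{prop:cover}.
\end{itemize}

\subsection*{Notation}
The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $X$, and $n$ is large in terms of $X$. We fix absolute constants $B_1,\dots,B_6$, each sufficiently large in terms of the previous ones. For an integer $N\in[\log n,n^{1/B_6}]$ set
\begin{gather*}
\rho=B_1\log N,\quad R=B_2\log N,\quad \delta_0=N^{-B_3},\quad R_0=B_4\log N,\quad\eta_0=N^{B_5}/n,\\
D=10^{-3}\log n,\qquad L=(\log n)^3.
\end{gather*}
The letters $c,C$ denote positive absolute constants that are \emph{independent of the $B_k$} and may change from line to line. We write $a\preceq b$ for $|a|\le N^Cb$. Thus $L$, $D$, $R_0$ and constants depending on $X$ are all $\preceq1$. A quantity is \emph{negligible} if it is at most $\delta_0^{-C}e^{-R_0/2}$. Such quantities stay negligible after multiplication by $N^Ce^{CR}$, and are smaller than $\delta_0^{10}$. Pairings $\langle\cdot,\cdot\rangle$ of functions on surfaces are bilinear.

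\section{Preliminaries}\label{s:prelim}

\subsection{Random covers}
Write $X=\Gamma\backslash\bbH$. Fix a compact fundamental domain $\cF$ and a point $o\in\cF$ that lies on no axis of an element of $\Gamma$. Put $|\beta|=d(o,\beta o)$. Let $\bbP$ be the uniform measure on $\operatorname{Hom}(\Gamma,S_n)$. A homomorphism $\varphi$ gives the cover $Y=\Gamma\backslash(\bbH\times[n])$ and the maps $\pi_i:\bbH\to Y$, $x\mapsto[x,i]$. Let $\Gamma_i$ be the stabilizer of $i$, and $\fix(\beta)$ the number of fixed points of $\varphi(\beta)$. Geodesic loops at $\pi_i(x)$ correspond to the nontrivial elements of $\Gamma_i$.

Call $\varphi$ \emph{tame} if each point of $Y$ has at most $(\log n)^2$ geodesic loops of length at most $4D$. In that case
\begin{equation}\label{eq:tame}
\text{a ball of radius $2D$ in $\bbH$ contains at most $2(\log n)^2$ points of any fiber of $\pi_i$.}
\end{equation}
The Hamming distance of $\varphi,\varphi_0$ is the number of pairs $(\alpha,k)$ with $\varphi(\alpha)k\neq\varphi_0(\alpha)k$, where $\alpha$ runs over the standard generators and their inverses.

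\begin{prop}\label{prop:cover}
There is a set $\Omega_0$ of tame homomorphisms with $\bbP(\Omega_0)\ge1-n^{-2/5}$ such that the following holds. Let $h(\varphi)$ be $L^{-2}$ times the Hamming distance from $\varphi$ to $\Omega_0$, and let $\Omega$ be the set of tame $\varphi$ with $h(\varphi)\le(\log n)^7$. Then for $\varphi\in\Omega$:
\begin{enumerate}[(a)]
\item $\sum_{0<|\beta|\le t}\fix(\beta)\le n^{1/2}e^t$ for $t\le2L$;
\item $Y$ is connected and $\lambda_1(Y)\gtrsim1/\log n$;
\item $\#\{\beta\in\Gamma_i\cap\Gamma_j:d(x,\beta y)\le t\}\asymp e^t/n^2$ for all $i\ne j$, $x,y\in\bbH$ and $t\ge L/4$.
\end{enumerate}
\end{prop}

This is proved in \S\ref{s:cover}. By (a),
\begin{equation}\label{eq:few}
\text{at most $n^{3/5}$ of the points $\pi_i(o)$ have a loop of length at most $2D$.}
\end{equation}
We work with the measure $\bbQ=2^{-h}\mathbf 1_\Omega\bbP$, which agrees with $\bbP$ on $\Omega_0$.

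\subsection{The hyperbolic plane}
For $\im z>0$ write $z=s(1-s)$ and $s=\frac12+\sigma$ with $\re\sigma>0$. We consider
\[
\mathcal D=\{z:\ 0\le\re z\le N,\ \im z\ge\eta_0,\ \re\sigma\le1\},
\]
where $|z|\lesssim N$. Let $\cP(x,\zeta)$ be the Poisson kernel normalized at $o$, and $d\zeta$ the visual probability measure. Radial kernels are written either as $g(d)$ or as $g(x,y)$. We use the following classical facts (see \cite[Chapter 4]{Bo} and \cite[Chapter 14]{DLMF}). The resolvent kernel is
\[
g(d)=g_s(d)=\frac{Q_{s-1}(\cosh d)}{2\pi}=\int_0^\infty e^{-\sigma t}W(t,d)\,dt,\qquad W(t,d)=\frac{(\cosh t-\cosh d)_+^{-1/2}}{2\sqrt2\,\pi}.
\]
It satisfies $|g|+|g'|\preceq1/d$ for $d\le1$, its imaginary part at $d=0$ is $O(1)$, and
\begin{equation}\label{eq:gasym}
g(d)=c_s(\cosh d)^{-s}\big(1+O(|s|e^{-2d})\big)\quad\text{for }e^d\ge4|s|,\qquad |c_s|\lesssim1.
\end{equation}
The spherical function $\Phi_s(x,y)=\int\cP(x,\zeta)^{1-s}\cP(y,\zeta)^s\,d\zeta$ satisfies
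\begin{equation}\label{eq:Phi}
|\Phi_s(d)|\lesssim(1+d)e^{(\re s-1)d},\qquad g_{1-s}-g_s=\kappa_0\Phi_s\ \ (|\sigma|<\tfrac12),\qquad\kappa_0:=\tfrac12\tan\pi\sigma.
\end{equation}
We also use interior elliptic estimates on unit balls. If $(\Delta-z)u=f$, then $|\nabla u|\preceq\sup|u|+\sup|f|$ on the ball of half the radius. If $f=0$, then also $|u|\preceq\|u\|_{L^2}$ there.

\begin{lem}\label{lem:wave}
Suppose $\phi\in C^2([0,\infty))$ vanishes for $t<t_0$, and $\max(d,t_0)\ge1$, where $d=d(x,y)$. Then $\int\phi(t)W(t,d)\,dt$ and its derivatives of order at most $2$ in $(x,y)$ are $O(\|\phi\|_{C^2}e^{-\max(d,t_0)/2})$. In particular, $\int_t^{t+1}W(\tau,d)\,d\tau\lesssim e^{-t/2}$ if $d\ge1$ or $t\ge2$.
\end{lem}
\begin{proof}
Put $\tilde\phi(\cosh t)=\phi(t)/\sinh t$. The integral is a constant times $\int_0^\infty\tilde\phi(v+\cosh d)v^{-1/2}dv$. Now $|\tilde\phi^{(k)}(v)|\lesssim\|\phi\|_{C^k}v^{-1-k}$ for $v\ge\cosh1$, and the derivatives of $\cosh d(x,y)$ are $O(\cosh d)$. Differentiate under the integral. The last claim follows since $W\ge0$.
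\end{proof}

The next lemma is Feynman's parametrization, used in the same way in \cite{HKPS}.

\begin{lem}\label{lem:feyn}
For $x,y\in B(o,2\rho)$ there is a complex measure $\fm_{x,y}$ on the segment $[x,y]$, of total variation $\preceq1$, such that
\[
\cP(x,\zeta)^s\cP(y,\zeta)^s=\int\cP(w,\zeta)^{2s}\,\fm_{x,y}(dw),\qquad\fm_{x,y}(\bbH)-\Phi_s(x,y)\preceq e^{C\rho}|\sigma|.
\]
\end{lem}
\begin{proof}
In the hyperboloid model $1/\cP(x,\zeta)$ is linear in $x$. Write $tx+(1-t)y=v_tw_t$ with $w_t\in[x,y]$ and $v_t\ge1$. The beta integral gives
\[
\cP(x,\zeta)^s\cP(y,\zeta)^s=\frac{\Gamma(2s)}{\Gamma(s)^2}\int_0^1(t(1-t))^{s-1}v_t^{-2s}\,\cP(w_t,\zeta)^{2s}\,dt,
\]
and the prefactor is $O(|s|^{1/2})$. At $s=\frac12$, integration in $\zeta$ gives $\fm_{x,y}(\bbH)=\Phi_{1/2}(x,y)$. Both $\fm_{x,y}(\bbH)$ and $\Phi_s(x,y)$ have $s$-derivative $\preceq e^{C\rho}$.
\end{proof}

\subsection{The parametrix}
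Fix a smooth $\psi$ equal to $1$ on $[0,R_0]$ and to $0$ beyond $R_0+1$, with bounded derivatives. Set
\[
p(d)=\int_0^\infty\psi(t)e^{-\sigma t}W(t,d)\,dt,\qquad e=(\Delta-z)(g-p).
\]
Both kernels vanish for $d\ge R_0+1$. By Lemma~\ref{lem:wave}, $g-p$ is negligible in $C^2$, and $|p|+|p'|\preceq e^{-d/2}$ for $d\ge1$. Let $P$ and $E$ be the kernels on $Y$ obtained by summing $p$ and $e$ over geodesic arcs, and let
\[
K=G-P,\qquad K_i(x,y)=K(\pi_ix,\pi_iy).
\]
The kernel $K$ is smooth and symmetric, $K=GE$, and $(\Delta-z)K=E$ in each variable. If $\varphi$ is tame, then \eqref{eq:tame} shows that
\begin{equation}\label{eq:PE}
E\text{ is negligible},\qquad|P(x,y)|+|\nabla P(x,y)|\preceq e^{-d(x,y)/2}\quad\text{for }d(x,y)\ge1.
\end{equation}
If moreover $\|K\|_\infty\le1$, then $\im G(x,x)\lesssim(\log n)^2$, and the Ward identity gives
\begin{equation}\label{eq:ward}
\int_Y|G(x,y)|^2\,dy=\frac{\im G(x,x)}{\im z}\preceq\frac1{\im z}.
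\end{equation}

\section{Proof of Theorems \ref{thm:fn}, \ref{thm:val} and \ref{thm:local}}\label{s:thms}

Let $\delta(z)=\delta_0^2$ if $|\sigma|\ge\delta_0^{3/2}$, and $\delta(z)=\delta_0$ otherwise. Since $|\sigma|^2=|z-\frac14|$, this threshold can only increase when $\im z$ decreases. We assume the following proposition, which is proved in \S\ref{s:improve}.

\begin{prop}\label{prop:improve}
Let $z\in\mathcal D$ and $\fp\ge\exp(-(\log n)^6)$. If $\bbQ(\|K\|_\infty>\delta(z))\le\fp$, then $\bbQ(\|K\|_\infty>\delta(z)/20)\le n^C\fp$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:local}]
1. Let $\varphi\in\Omega$. The kernel $K(x,y)$ is holomorphic in $z$. Since $K=PE+EGE$, it is bounded by $n^3$ for $\im z\ge\eta_0/4$ and $|z|\le10N$. Hence it is $n^5$-Lipschitz in $z$ near $\mathcal D$.

If $\re\sigma\ge1$, then $K$ is the absolutely convergent sum of $g-p$ over all arcs, and $|g-p|\lesssim e^{-3\max(d,R_0)/2}$ by Lemma~\ref{lem:wave}. There are $O(e^t)$ arcs of length at most $t$, so $K$ is negligible. For $0\le\re z\le N$ this applies whenever $\im z\ge3\sqrt N$.

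2. Fix $\re z\in[0,N]$. Let $\mathcal E(\eta)$ be the event that $\|K\|_\infty\le\delta(z)/10$ for all $\im z\ge\eta$. Consider the disk of radius $\eta/2$ centered at height $\eta$, slit along the upward radius. Seen from a point at most $\eta/L$ below the center, the circle has harmonic measure $O(L^{-1/2})=o(1/\log n)$. On $\mathcal E(\eta)$, the two constants theorem therefore gives $\|K\|_\infty\le\delta(z)$ for $\im z\ge(1-1/L)\eta$.

Apply Proposition~\ref{prop:improve} on an $n^{-7}$-net of the new segment, and compare each point with the net point above it. We obtain
\[
\bbQ\big(\mathcal E((1-1/L)\eta)^c\big)\le n^C\max\big\{\bbQ(\mathcal E(\eta)^c),\exp(-(\log n)^6)\big\}.
\]
We reach $\eta_0$ after $O((\log n)^4)$ steps, so $\bbQ(\mathcal E(\eta_0)^c)\le n^{-20}$.

3. Take a union bound over $N$ and over an $n^{-7}$-net of values of $\re z$. On a subset of $\Omega_0$ of probability at least $1-n^{-1/3}$, we get $\|K\|_\infty\le\delta_0$ for all $N$ and all $z\in\mathcal D$. The sum in the theorem, with $B=B_4$, differs from $P$ by a negligible amount.
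\end{proof}

In the next two proofs we work on the event just constructed, and enlarge $A$ at the end.

\begin{proof}[Proof of Theorem \ref{thm:fn}]
Let $\|u_j\|_{L^2}=1$ and $N=\lceil\max(\lambda_j,\log n)\rceil$. If $N\le n^{1/B_6}$, take $z=\lambda_j+\ii\eta_0$. The spectral expansion gives
\[
|u_j(x)|^2\le\eta_0\im G(x,x)\lesssim N^{B_5}(\log n)^2/n.
\]
Otherwise \eqref{eq:main} follows from the local Sobolev bound $\|u_j\|_\infty\lesssim1+\lambda_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:val}]
Let $\mu$ be the eigenvalue counting measure divided by the area of $X_n$. Let $\mu_0=\frac1{4\pi}\tanh(\pi\sqrt{(\lambda-1/4)_+})\,d\lambda$ be the spectral measure of $\bbH$. Bounded geometry gives $\mu([0,\lambda])\lesssim1+\lambda$, so we may assume $N\le n^{1/B_6}$.

Let $\theta_\eta(\lambda)=\frac1\pi\frac\eta{\lambda^2+\eta^2}$. Average $\im G(x,x)$ over $x$ and use \eqref{eq:few}. This gives $(\mu-\mu_0)*\theta_\eta=O(1/N)$ on $[0,N]$ for $\eta_0\le\eta\le1$. In particular $\mu([\lambda-\eta,\lambda+\eta])\lesssim\eta$ in this range.

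The function $|\mathbf 1_I-\mathbf 1_I*\theta_{\eta_0}|$ is $O(\min(1,\eta_0/\operatorname{dist}(\lambda,\partial I)))$, and it is $O(\eta_0N/\lambda^2)$ for $\lambda\ge2N$. By dyadic summation, its integral against $\mu$ or $\mu_0$ is $O(\eta_0N)$. Hence $\mu(I)-\mu_0(I)=O(|I|/N+\eta_0N)$.
\end{proof}

\section{Switching}\label{s:switch}

From now on $z\in\mathcal D$ is fixed and $\delta=\delta(z)$.

\subsection{Moves}
Given $x_0\in\cF$ and $\zeta\in\partial\bbH$, take upper half-plane coordinates with $x_0=\ii$ and $\zeta=\infty$. Let $\ell$ be the geodesic $|w|=e^R$, traversed counterclockwise at unit speed with $\ell(0)=\ii e^R$. Its \emph{far side} is the one containing $\zeta$, and the other is the \emph{near side}. Put
\[
\cH=\{|w|\ge e^{R-1}\},\qquad\cH^+=\{|w|\ge e^{0.9R}\},\qquad T=3R_0.
\]
Let $\mathcal A(\ell)$ be the set of $\gamma\in\Gamma$ with translation length $L_\gamma\in[0.9L,L]$ whose oriented axis passes within $\frac1{10}$ of $\ell(-T)$ and then of $\ell(T)$. We parametrize this axis as $a(t)$, with $a(0)$ closest to $\ell(0)$. It lies in $\cH$, has a near and a far side, and satisfies $d(o,a(t))=R+|t|+O(1)$.

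A \emph{move} is a tuple $m=(i,i',x_0,\zeta,\gamma,j)$ with $i,i',j\in[n]$, $j\neq i$ and $\gamma\in\mathcal A(\ell)$. We call $\pi_i(o)$ and $\pi_{i'}(o)$ the \emph{marked points}. We use two measures $\nu$ on moves.
\begin{itemize}
\item \emph{Pinned:} $i,i'$ are fixed and $x_0=o$.
\item \emph{Uniform:} $i=i'$ is uniform in $[n]$ and $x_0$ is uniform in $\cF$.
\end{itemize}
In both, $\zeta$ has the visual law from $x_0$, and each pair $(\gamma,j)$ has mass $ne^{2T-L}$. Neither measure depends on $\varphi$.

The move is \emph{closed} for $\varphi$ if $\gamma\in\Gamma_i\cap\Gamma_j$. Then $c_1=\pi_i\circ a$ and $c_2=\pi_j\circ a$ are closed geodesics of period $L_\gamma$, called the \emph{cuts}. Let $I=[o,a(0))$. A closed move is \emph{admissible} if the cuts are simple, disjoint, and miss $\pi_i(I)$ and $\pi_j(I)$.

For an admissible move, let $Y_0$ be $Y$ cut open along $c_1$ and $c_2$. Glue the near side of each cut to the far side of the other, matching the parameter $t$. The result $Y'$ is a cover of $X$ with the same labeled fiber over $o$. Call its monodromy $\varphi^m$, and mark objects on $Y'$ with a prime. By the condition on $I$, just next to $a$ we have $\pi_i'=\pi_i$ on the near side and $\pi'_i=\pi_j$ on the far side, and likewise with $i,j$ exchanged. Hence $m$ is admissible for $\varphi^m$, and $(\varphi^m)^m=\varphi$. Therefore
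\begin{equation}\label{eq:invol}
(\varphi,m)\mapsto(\varphi^m,m)\ \text{ preserves }\bbP\otimes\nu\text{ on admissible pairs.}
\end{equation}

\subsection{Typical moves}
Let $\Sigma\subset\bbH$ consist of the axes of all $\beta\in\Gamma_i$ with $0<|\beta|\le D$, and of the points $\beta o$ with $\beta\in\Gamma$, $|\beta|\le D$ and $\pi_i(\beta o)$ marked. Call $\ell$ \emph{good} if $\cH^+\cap\Sigma=\emptyset$. A closed move is \emph{typical} if $\ell$ is good and the following hold whenever $0,t_1,t_2$ lie in an interval of length $2L/3$.
\begin{enumerate}[(T1)]
\item If $|t_2|\ge D/3$, then $c_1(t_2)$ is farther than $3R_0$ from the marked points and has no loop of length at most $D/10$.
\item If $|t_2|\ge\max(|t_1|,D/3)$ and $|t_1-t_2|>D/10$, then $c_1(t_1)\ne c_1(t_2)$.
\item The point $c_2(t_2)$ is farther than $9D$ from $c_1(t_1)$ and from the marked points.
\item We have $d(\beta a(t_1),a(t_2))>9D$ for all nontrivial $\beta\in\Gamma_j$.
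\item We have $|G|+|\nabla G|\le e^{-R_0}$ on $B(c_2(t_2),2R_0)\times B(q,2R_0)$, where $q$ is $c_1(t_1)$ or a marked point.
\end{enumerate}
Any two parameters can be brought to such a position modulo $L_\gamma$. So (T3) and (T4) imply that the $4D$-neighborhood of $c_2$ is an embedded cylinder, disjoint from the $4D$-neighborhood of $c_1$. We call it the \emph{collar}.

\begin{lem}\label{lem:geom}
Let $\varphi$ be tame and $m$ typical.
\begin{enumerate}[(a)]
\item The move is admissible, $\varphi^m$ is tame, and $h(\varphi^m)\le h(\varphi)+1$.
\item The marked points are at distance at least $R/10-1$ from the cuts.
\item Let $y\in B(o,2\rho)$. Every geodesic arc in $Y'$ of length at most $R_0+2$ from $\pi_{i'}(y)$ to the cuts ends on $c_1'$. It is the image under $\pi_i$ of a segment $[\beta y,a(t)]$ with $\beta o\in\Sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
1. Let $\beta\in\Gamma_i$ with $0<|\beta|\le D$. Its axis is at distance at least $R/10-1$ from $\cH$. The projection of $\cH$ to this axis is therefore shorter than the systole of $X$, so $\beta\cH\cap\cH=\emptyset$. Also $o\notin\beta\cH$, since $\beta^{-1}o\in\Sigma$. The complement of $\beta\cH$ is convex, so it contains $I$. Hence $c_1([-D/3,D/3])$ is simple and misses $\pi_i(I)$. Conditions (T1) and (T2) exclude all other intersections of $c_1$ with itself or with $\pi_i(I)$, and the collar takes care of $c_2$. Thus $m$ is admissible. The lifts of the generators cross the cuts $O(L)$ times in total, which gives the bound on $h$.

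2. The $4D$-neighborhood of the cuts in $Y'$ consists of the cut-open neighborhood of $c_1$ and the two halves of the collar. Sending $\pi_j(w)$ to $\pi_i(w)$ on the collar defines a local isometry from this neighborhood to $Y$. If a point of $Y'$ is within $2D$ of the cuts, its loops of length at most $4D$ are thereby mapped injectively to loops at one point of $Y$. At any other point such loops avoid the cuts. So $\varphi^m$ is tame.

3. Suppose a lift $\beta o$ of a marked point under $\pi_i$ is within $3R_0$ of $a(t)$, with $|t|\le L_\gamma/2$. Then $|t|<D/3$ by (T1), so $\beta o\in\Sigma$ and $\beta o\notin\cH^+$. With (T3) this proves (b).

By (T3), an arc as in (c) first meets the cuts on a side of $c_1$. If continued, it would enter half of the collar and move away from the cuts. So the first meeting is its endpoint, and it is an arc of $Y$ ending on $c_1$. It lifts to $[\beta y,a(t)]$ with $\beta o\in\Sigma$, as above. Since $\beta y$ is on the near side, the arc ends on $c_1'$.
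\end{proof}

\begin{lem}\label{lem:count}
Let $\varphi\in\Omega$ with $\|K\|_\infty\le1$, and fix $i,i',x_0$.
\begin{enumerate}[(a)]
\item For each $\zeta$ and each $j\ne i$, the closed moves have mass $\asymp1/n$.
\item The set of $\zeta$ for which $\ell$ is not good has measure $\preceq e^{-0.9R}$. It is empty if $i=i'$ and $\pi_i(o)$ has no loop of length at most $D$.
\item For each $\zeta$, the closed moves violating one of \textup{(T1)--(T5)} have mass at most $e^{-R_0}$.
\end{enumerate}
\end{lem}
\begin{proof}
1. For $\gamma\in\mathcal A(\ell)$ we have $d(\ell(T),\gamma\ell(-T))\le L-2T+1$. So the upper bound in (a) follows from Proposition~\ref{prop:cover}(c).

For the lower bound, conjugate so that $\ell(t)=\mathsf a_t\ii$ with $\mathsf a_t=\operatorname{diag}(e^{t/2},e^{-t/2})$. Let $v$ be a large constant depending on $X$, and put $T'=T+3v$ and $H^2=e^{L-2T'-1}$. Write $\gamma=\mathsf a_{T'}\mathsf h\,\mathsf a_{T'}$, and recall that $\|\mathsf h\|_{\rm HS}^2=2\cosh d(\ii,\mathsf h\ii)$. By Proposition~\ref{prop:cover}(c), there are $\asymp H^2/n^2$ elements $\gamma\in\Gamma_i\cap\Gamma_j$ with $\|\mathsf h\|_{\rm HS}\le H$.

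If the first row of $\mathsf h$ has norm at most $e^{-v}H$, then $\|\mathsf a_v\mathsf h\|_{\rm HS}^2\le2e^{-v}H^2$. This happens for $O(e^{-v}H^2/n^2)$ elements, and the same holds for the first column. For the remaining elements, which are at least half, $\det\mathsf h=1$ forces $|\mathsf h_{11}|\ge e^{-2v}H/5$. Then
\[
\gamma=\begin{pmatrix}e^{T'}\mathsf h_{11}&\mathsf h_{12}\\\mathsf h_{21}&e^{-T'}\mathsf h_{22}\end{pmatrix}
\]
has translation length in $[L-O(v),L]$. Its repelling and attracting fixed points have moduli $\lesssim e^{-T-v}$ and $\gtrsim e^{T+v}$. Hence $\gamma\in\mathcal A(\ell)$, proving (a).

2. By tameness, $\Sigma$ consists of $\preceq1$ points and geodesics. A given point, or an endpoint of a given geodesic, lies in the closure of $\cH^+$ with probability $O(e^{-0.9R})$. In the second case of (b), $\Sigma=\{o\}$. This proves (b).

3. For (c) we first replace the axis by a Haar random unit speed geodesic $\sfb$. A violation at $t_1,t_2$ is witnessed on an interval $J=[t^-,t^+]\ni0$ with integer endpoints and $|J|\le3L/4$. The geodesics $\sfb$ with $d(\sfb(t),a(t))\le1$ on $J$ have Haar measure $\gtrsim e^{-|J|}$. Conversely, for given $\sfb$ and $j$, any such $\gamma$ satisfies $d(\sfb(t^+),\gamma\sfb(t^-))\le L-|J|+2$, so there are $O(e^{L-|J|}/n^2)$ of them. Thus the mass in (c) is
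\begin{equation}\label{eq:haar}
\preceq e^{2T}\max_{t_1,t_2\in\mathbb Z}\ \frac1n\sum_j\operatorname{Haar}\{\sfb:\ \sfb(0)\in B(o,3R),\ (\sfb,j)\text{ is a violation at }t_1,t_2\},
\end{equation}
where all distances in (T1)--(T5) are relaxed by $O(1)$.

4. For fixed $\sfb$, there are $O(e^{10D})$ values of $j$ violating (T3). Among the others, at most $e^{CR_0}/\im z$ violate (T5), by \eqref{eq:ward} and the elliptic estimates.

For (T4), the number of violating $j$ is a $\Gamma$-invariant function of $\sfb$. At the cost of a factor $e^{CR}$ we may integrate over the unit tangent bundle of $X$. By invariance under the geodesic flow we may then take $t_1=0$ and $\sfb(0)\in\cF$. Only elements with $|\beta|\le|t_2|+10D$ matter, and for each of them $d(\beta\sfb(0),\sfb(t_2))\le10D$ has probability $O(e^{10D-|t_2|})$. By Proposition~\ref{prop:cover}(a), the total is $O(e^{CR}n^{-1/2}e^{20D})$.

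5. It remains to treat (T1) and (T2). Let $Z\subset\bbH$ be the preimage under $\pi_i$ of a ball of radius $4R_0$, or of the set of points having a loop of length at most $D/10+O(1)$. We claim that
\begin{equation}\label{eq:sparse}
\operatorname{area}(Z\cap B(w,\tau))\preceq e^{4R_0}e^{\tau-D/20}\qquad(w\in\bbH,\ \tau\ge D/10).
\end{equation}
A ball of radius $\tau$ is covered by $O(e^{\tau-D/10})$ balls of radius $D/10$, so take $\tau=D/10$. The first case then follows from \eqref{eq:tame}. In the second, tameness leaves $\preceq1$ elements of $\Gamma_i$ to consider. Each confines us to distance $D/20+O(1)$ from its axis, which is area $O(De^{D/20})$ inside the ball. This proves \eqref{eq:sparse}.

By symmetry let $t_2>0$. Put $t_0=0$ for (T1) and $t_0=\max(t_1,0)$ for (T2). Then $t_2-t_0\ge D/10-O(1)$. Apply to $\sfb$ the unstable horocycle flow for a uniformly random time in $[-e^{-t_0},e^{-t_0}]$. This preserves Haar measure and moves $\sfb(t)$ by $O(1)$ for $t\le t_0$. The point $\sfb(t_2)$ becomes uniform on a horocyclic arc of length $2e^{t_2-t_0}$ inside $B(\sfb(t_0),t_2-t_0+1)$. A violation places it in one of $O(1)$ sets $Z$ determined by the original $\sfb$. Applying \eqref{eq:sparse} to the unit neighborhood of the arc shows that this has probability $\preceq e^{4R_0-D/20}$.

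Altogether, \eqref{eq:haar} is at most $e^{CR_0}\big(e^{-D/20}+n^{-1/2}e^{20D}+(n\eta_0)^{-1}\big)\le e^{-R_0}$.
\end{proof}

\subsection{A tail bound}
The following double counting argument is in the spirit of the switching method \cite{Mc} and of concentration by exchangeable pairs \cite{Ch}. Fix
\begin{equation}\label{eq:G}
\cG\subset\{\varphi\in\Omega:\|K\|_\infty\le\delta\}\quad\text{with}\quad\bbQ(\cG^c)\le\fp,\qquad\fp\ge\exp(-(\log n)^6).
\end{equation}
Let $\mathcal R(\varphi)$ be the set of admissible $m$ such that $\varphi^m\in\cG$ and $m$ is typical for $\varphi^m$.

\begin{lem}\label{lem:tail}
Let $S(\varphi)$ and $\xi(\varphi,m)$ take values in $[0,n]$, and let $\epsilon\ge1/n$. Suppose that for all $\varphi\in\cG$:
\begin{enumerate}[(A)]
\item $S(\varphi)\le\int_{m\text{ typical}}\xi(\varphi,m)\,d\nu+\epsilon$;
\item if $S(\varphi)>0$, then $\int_{\mathcal R(\varphi)}\xi(\varphi^m,m)\,d\nu\le\epsilon$;
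\item $|S(\varphi^m)-S(\varphi)|\le\epsilon$ whenever $m$ is typical and $\varphi^m\in\cG$.
\end{enumerate}
Then $\bbQ(\varphi\in\cG:S(\varphi)>N^8\epsilon)\le n^C\fp$.
\end{lem}
\begin{proof}
For $0\le k\le(\log n)^7$, let $\cG_k=\{\varphi\in\cG:S>(N^8-k)\epsilon\}$ and $I_k=\int_{\cG_k}S\,d\bbQ$. On $\cG_k$ we have $S\ge8\epsilon$, so $S\le\frac87\int_{\rm typical}\xi\,d\nu$ by (A).

The covers with $h>(\log n)^7-1$ have measure at most $\fp$. For any other $\varphi\in\cG_k$ and typical $m$, Lemma~\ref{lem:geom}(a) gives $\bbQ(\{\varphi\})\le2\bbQ(\{\varphi^m\})$. By (C), either $\varphi^m\in\cG_{k+1}$ or $\varphi^m\in\Omega\setminus\cG$. Now change variables by \eqref{eq:invol}. The closed moves of any cover in $\Omega$ have mass $O(1)$, by Step 1 of the previous proof. So the second alternative contributes at most $n^C\fp$, and (B) gives
\[
I_k\le\frac{16}7\int_{\cG_{k+1}}\int_{\mathcal R(\varphi)}\xi(\varphi^m,m)\,d\nu\,d\bbQ+n^C\fp\le\frac27I_{k+1}+n^C\fp.
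\]
Iterating, we get $I_0\le n^C\fp$. Finally, $\bbQ(\cG_0)\le I_0/\epsilon$.
\end{proof}

\section{Proof of Proposition \ref{prop:improve}}\label{s:improve}

We start with $\cG=\{\varphi\in\Omega:\|K\|_\infty\le\delta\}$. To \emph{shrink} $\cG$ means to remove a set of measure at most $n^C\fp$ and then replace $\fp$ by $n^C\fp$, so that \eqref{eq:G} persists. We do this a bounded number of times. On $\cG$ we have $|\nabla K|\preceq\delta$. Let $\kappa=\kappa(\varphi)$ be the mean of $K(x,x)$ over $Y$.

\subsection{The effect of a move}
For an admissible move, let $\cB(u',u)=\int_{\partial Y_0}(u'\partial_{\rm out}u-u\,\partial_{\rm out}u')$. Green's formula on $Y_0$ gives
\begin{equation}\label{eq:green}
G'(x,y)=G(x,y)-\cB\big(G'(x,\cdot),G(\cdot,y)\big).
\end{equation}
We write $\Fl(u',u)=\int(u'\partial_{\mathbf n}u-u\,\partial_{\mathbf n}u')$ for the flux through $a([-L_\gamma/2,L_\gamma/2])$, where $\mathbf n$ points to the far side. We write $\Fl_\ell$ for the flux through $\ell$. The contribution of the far side of $c_2$ to $-\cB$ is $\Fl$.

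\begin{lem}\label{lem:lip}
Suppose $\varphi,\varphi^m\in\cG$. If $x,y$ are at distance at least $R/20$ from the cuts, then $|K'(x,y)-K(x,y)|\le e^{-cR}\delta$. Consequently $|\kappa'-\kappa|\le e^{-cR}\delta$.
\end{lem}
\begin{proof}
By continuity assume $x\ne y$. Insert $G=P+K$ and $G'=P'+K'$ in \eqref{eq:green}. By \eqref{eq:PE}, the terms of $\cB$ containing $K$ or $K'$ are $\preceq e^{-R/40}\delta+\delta^2$. It remains to show that $P-P'-\cB(P',P)$ is negligible.

Let $W(t)$ and $W'(t)$ be the sums of the wave kernel over arcs in $Y$ and $Y'$. For large $\re\sigma$, \eqref{eq:green} is the Laplace transform of the distributional identity
\[
W(t)-W'(t)=\int_0^t\cB(W'(t-\tau),W(\tau))\,d\tau.
\]
Pairing this with $\psi(t)e^{-\sigma t}$ gives
\[
P-P'-\cB(P',P)=\iint_{t,\tau\ge0}\big(\psi(t+\tau)-\psi(t)\psi(\tau)\big)e^{-\sigma(t+\tau)}\,\cB(W'(t),W(\tau))\,dt\,d\tau.
\]
The weight is supported in $\{t+\tau\ge R_0\}\cap[0,R_0+1]^2$. In the term where the normal derivative falls on $W(\tau)$, integrate first in $\tau$. By Lemma~\ref{lem:wave} and \eqref{eq:tame}, the result is $\preceq e^{-(R_0-t)/2}$. The integral of $W'$ over $[t,t+1]$ is $\preceq e^{-t/2}$, so this term is $\preceq e^{-R_0/2}$. The other term is symmetric.

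The last claim follows because the points within $R/20$ of the cuts have area $O(Le^R)$.
\end{proof}

We next construct sources that radiate to one side of $\ell$. Let $\chi_\ell$ be a fixed smooth increasing function of the signed distance to $\ell$. We take it equal to $0$ on the near side and up to distance $1$ on the far side, and equal to $1$ beyond distance $2$. For $x\in B(o,2R)$ on $\ell$ or on its near side, set
\[
f_x=(\Delta-z)\big(\chi_\ell\,g(x,\cdot)\big),\qquad f_x^\flat=f_x\mathbf 1_{B(o,R_0)}.
\]
The function $f_x$ is supported within distance $2$ of $\ell$, and $|f_x(w)|\preceq e^{-d(x,w)/2}$. Moreover $g*f_x=\chi_\ell g(x,\cdot)$. Since $f_x-f_x^\flat$ is negligible in $L^1\cap L^\infty$,
\begin{equation}\label{eq:oneside}
p*f_x^\flat-\chi_\ell\,g(x,\cdot)\ \text{ is negligible in }C^1.
\end{equation}
The function $p*f^\flat_x$ is supported in $B(o,2R_0+1)$. In this ball, the support of $\chi_\ell$ lies strictly on the far side of $a$.

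For a typical move, let $F_x$ be the push-forward of $f_x^\flat$ by $\pi_j$. It lives in the far half of the collar, so it is also the push-forward by $\pi_i'$. By \eqref{eq:oneside}, $PF_x$ is negligible in $C^1$ on the cuts. Together with (T5), this shows that, up to negligible errors in $C^1$,
\begin{equation}\label{eq:GF}
GF_x=0\ \text{ on $c_1$ and on the $2R_0$-balls around the marked points},\qquad GF_x=KF_x\ \text{ on }c_2.
\end{equation}

\subsection{Pointwise estimates}
Fix $i,i'$ and a complex measure $\omega$ on $B(o,2\rho)^2$ of total variation at most $1$. Put
\[
K[\omega]=\int K(\pi_ix,\pi_{i'}y)\,\omega(dx,dy),\qquad\hat\omega(\zeta)=\int\cP(x,\zeta)^s\cP(y,\zeta)^s\,\omega(dx,dy).
\]
Let $\mathsf d_{x,y}$ denote the unit mass at $(x,y)$.

\begin{lem}\label{lem:point}
Outside a set of measure $n^C\fp$, the following hold on $\cG$.
\begin{enumerate}[(i)]
\item If $\omega=\mathsf d_{x,y}$ with $x,y\in\cF$, and the marked points are at distance at least $\rho/10$, then $K[\omega]\preceq e^{-c\rho}\delta$.
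\item If $i=i'$, $\hat\omega\equiv0$, and $\pi_i(o)$ has no loop of length at most $R/20$, then $|K[\omega]|\le e^{-cR}\delta$.
\item If $\omega=\mathsf d_{x,y}$ with $x,y\in\cF$, and $\delta_1$ is a number such that $\frac1n\sum_j\sup_{B(o,2\rho)^2}|K_j|\le\delta_1$ on all of $\cG$, then $K[\omega]\preceq\delta_1+e^{-c\rho}\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
We apply Lemma~\ref{lem:tail} with the pinned measure. Let $S=|K[\omega]|$; in (i) and (ii), multiply it by the indicator of the geometric hypothesis. By Lemma~\ref{lem:geom}(b), a typical move changes neither this hypothesis nor the maps $\pi_i,\pi_{i'}$ on $B(o,2\rho)$. So (C) holds with $\epsilon=e^{-cR}\delta$, by Lemma~\ref{lem:lip}.

1. We verify (A). The function $\bar\chi=\int\chi_\ell\,d\zeta$ is radial about $o$ and vanishes on $B(o,R)$. It tends at infinity to a constant $1/M$ with $M\asymp e^R$. The support of $\nabla\chi_\ell$ meets the circle of radius $d$ in angular measure $O(e^{CR-d})$. Hence $1-M\bar\chi$ and its gradient are $O(e^{CR-d})$.

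Thus $v=(1-M\bar\chi)g(x,\cdot)$ is integrable, with $\|v\|_{L^1}\le e^{CR}$. For $u$ bounded in $C^1$ with $\Delta u$ bounded, integration by parts gives
\[
M\int\langle f_x,u\rangle\,d\zeta=u(x)-\langle v,(\Delta-z)u\rangle.
\]
For $u=K(\pi_i\,\cdot,\pi_{i'}y)$, the last term is negligible. So, up to a negligible error, $|K[\omega]|\le\int\xi_0\,d\zeta$, where
\[
\xi_0(\varphi,m)=M\Big|\iint f_x^\flat(w)K(\pi_iw,\pi_{i'}y)\,dw\,\omega(dx,dy)\Big|\preceq e^{R/2+C\rho}\delta.
\]
By Lemma~\ref{lem:count}(b), the $\ell$ that are not good contribute at most $e^{-R/3}\delta$. For good $\ell$, the typical moves have mass $\gtrsim1$. So (A) holds when $\xi$ is a large constant times $\xi_0$.

By the same bound on $\xi_0$ and Lemma~\ref{lem:count}, the moves that are not typical for $\varphi$ contribute $O(e^{-R/3}\delta)$ to (B). From now on, $m\in\mathcal R(\varphi)$ is typical for $\varphi$.

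2. We have $\xi_0(\varphi^m,m)=M|\int K'F_x(\pi_{i'}y)\,d\omega|$. The value $P'F_x(\pi_{i'}y)$ is a sum of $\preceq1$ values of $p*f_x^\flat$ at points of $B(o,2R_0+1)$. None of these points is in the support of $\chi_\ell$, because $\pi_{i'}y$ is outside the collar. So this value is negligible by \eqref{eq:oneside}.

Now apply \eqref{eq:green} and \eqref{eq:GF}, and split $G'=P'+K'$ inside $\cB$. By Lemma~\ref{lem:geom}(c), $P'(\pi_{i'}y,\cdot)$ vanishes near $c_2'$. We obtain
\begin{equation}\label{eq:key}
K'F_x(\pi_{i'}y)-\Fl\big(P'(\pi_{i'}y,\pi_i'\,\cdot),U_x\big)\preceq\delta^2,\qquad U_x(w):=\int K_j(w,w')f_x^\flat(w')\,dw'.
\end{equation}
The error contributes at most $e^{-R}\delta$ to $\xi_0$. By Lemma~\ref{lem:geom}(c) again, near each point of $a$ the first argument of $\Fl$ is a sum of terms $p(\beta y,\cdot)$, with $\beta$ in a subset of
\[
\mathcal Y=\{\beta:|\beta|\le D,\ \pi_i(\beta o)=\pi_{i'}(o)\},\qquad\#\mathcal Y\preceq1.
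\]
In case (ii), the term $\beta=1$ is always present.

3. In the coordinates of \S\ref{s:switch} we have $\cP(q,\zeta)=\im q$. For $|w|\ge e^{R-5}$ and $|q|\le e^{0.9R+2\rho}$,
\begin{equation}\label{eq:cosh}
\cosh d(q,w)=\frac{\cosh d(o,w)}{\cP(q,\zeta)}\Big(1+O\Big(\frac{1+|q|}{|w|}\Big)\Big).
\end{equation}
This applies to $q=x$, and to $q=\beta y$ because $\ell$ is good. Thus
\[
|f_x(w)|\preceq\cP(x,\zeta)^{1/2}e^{-d(o,w)/2},\qquad|p(\beta y,a(t))|+|\nabla p(\beta y,a(t))|\preceq\cP(\beta y,\zeta)^{1/2}e^{-(R+|t|)/2}.
\]
Let $\Theta_{j,\ell}=\sup_{B(\ell(0),\rho)^2}|K_j|\le\delta$. Split both integrals at distance $\rho/2$ from $\ell(0)$. Then $M$ times the contribution of $\beta$ to the flux in \eqref{eq:key} is
\[
\preceq\cP(x,\zeta)^{1/2}\,\cP(\beta y,\zeta)^{1/2}\,\big(\Theta_{j,\ell}+e^{-c\rho}\delta\big).
\]
Furthermore, $\int\cP(\beta y,\zeta)^{1/2}d\zeta\preceq e^{-d(o,\beta y)/2}$ by \eqref{eq:Phi}.

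In case (i), every $\beta\in\mathcal Y$ has $|\beta|\ge\rho/10$, which gives (B). In case (iii), translating by an element of $\Gamma$ shows that $\frac1n\sum_j\Theta_{j,\ell}\le\delta_1$ for every $\ell$. Each $j$ has mass $O(1/n)$, so (B) follows again.

4. In case (ii), the elements $\beta\ne1$ have $|\beta|>R/20$ and contribute $\preceq e^{C\rho-R/40}\delta$. For $\beta=1$, \eqref{eq:gasym} and \eqref{eq:cosh} give
\[
g(x,w)-\cP(x,\zeta)^sg(o,w)\preceq e^{C\rho-R}e^{-d(o,w)/2}\qquad(x\in B(o,2\rho),\ |w|\ge e^{R-5}).
\]
The elliptic estimates give the same bound for the gradient in $w$. We may therefore replace $f_x^\flat$ by $\cP(x,\zeta)^sf^\flat_o$, and $p(y,\cdot)$ by $\cP(y,\zeta)^sp(o,\cdot)$. This changes $\xi_0$ by $\preceq e^{C\rho-R}\delta$. The integral against $\omega$ is then a multiple of $\hat\omega(\zeta)=0$. So (B) holds with $\epsilon=e^{-cR}\delta$.
\end{proof}

\subsection{The kernel near the diagonal}
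For a geodesic $\ell$, put $\Xi_{j,\ell}=\sup_{B(\ell(0),\rho)^2}|K_j-\kappa\Phi_s|$.

\begin{lem}\label{lem:diag}
After shrinking $\cG$, every $\varphi\in\cG$ satisfies
\begin{gather}
K(x,y)\preceq e^{-c\rho}\delta\quad\text{whenever }d(x,y)\ge\rho/5,\label{eq:far}\\
|\sigma\kappa|\le e^{-cR}\delta,\qquad\frac1n\sum_j\sup_{B(o,2\rho)^2}|K_j-\kappa\Phi_s|\le e^{-cR}\delta.\label{eq:near}
\end{gather}
In particular, $\frac1n\sum_j\Xi_{j,\ell}\le e^{-cR}\delta$ for every $\ell$.
\end{lem}
\begin{proof}
1. Let $z_2=2s(1-2s)$, so that $\Delta\cP^{2s}=z_2\cP^{2s}$. Let $\phi\geq0$ be a smooth radial bump of integral $1$ and radius $r=e^{-c_1R}$, where $c_1$ is a tenth of the constant in Lemma~\ref{lem:point}(ii). For $q\in\cF$ and $x,y\in B(o,2\rho)$, consider
\[
\omega_q=\int\big((\Delta-z_2)\phi\big)(q,w)\,\mathsf d_{w,w}\,dw,\qquad\omega_{x,y}=\mathsf d_{x,y}-\int\mathsf d_{w,w}\,\fm_{x,y}(dw).
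\]
Their total variations are $\preceq r^{-2}$ and $\preceq1$. Both have $\hat\omega\equiv0$, the second by Lemma~\ref{lem:feyn}.

Apply Lemma~\ref{lem:point}(ii) to these measures after normalizing them, and apply Lemma~\ref{lem:point}(i). Do this for all sheets and for all parameters in $n^{-3}$-nets. The pairings with $K$ are $n$-Lipschitz in the parameters, so the conclusions extend to all parameters. This proves \eqref{eq:far}.

2. Let $b(x)=K(x,x)$, and let $\|\cdot\|_2$ be the $L^2$ norm on $Y$ for the normalized area. We have $K[\omega_q]=(\Delta-z_2)(\phi*b)(\pi_iq)$. On the few sheets in \eqref{eq:few} we use the trivial bound. We get $\|(\Delta-z_2)(\phi*b)\|_2\le r\delta$.

Write $z_2=\frac14-\tau^2$ with $\tau=\frac12+2\sigma$. A nonzero eigenvalue of $Y$ is $\frac14-\tau_k^2$ with $|\re\tau_k|\le\frac12-\min(\lambda_1,\frac14)$. Its distance to $z_2$ is $|\tau-\tau_k||\tau+\tau_k|\gtrsim(\log n)^{-2}$, by Proposition~\ref{prop:cover}(b). Also $|z_2|\ge2|\sigma|$, the mean of $\phi*b$ is $\kappa$, and $b-\phi*b\preceq r\delta$. Therefore
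\[
|\sigma\kappa|+\|b-\kappa\|_2\preceq r\delta.
\]

3. Since $|\nabla b|\preceq\delta$, averaging over balls of radius $r^{1/2}$ gives
\[
\frac1n\sum_j\sup_{B(o,2\rho)}|b\circ\pi_j-\kappa|\preceq r^{1/2}\delta+r^{-1/2}e^{C\rho}\|b-\kappa\|_2\le e^{-cR}\delta.
\]
The bound on $K[\omega_{x,y}]$ now lets us replace $K_j(x,y)$ by $\kappa\,\fm_{x,y}(\bbH)$, with the error allowed in \eqref{eq:near}. The sheets in \eqref{eq:few} contribute a negligible amount. Finally, $\kappa(\fm_{x,y}(\bbH)-\Phi_s(x,y))\preceq e^{C\rho}|\sigma\kappa|$ by Lemma~\ref{lem:feyn}.
\end{proof}

\subsection{The edge of the spectrum}
In this subsection $|\sigma|\le1/N$. Let $f=f_{\ell(0)}$, and let $\tilde f$ be its reflection in $\ell$. Put
\[
u=\Phi_s*f,\qquad\tilde u=\Phi_s*\tilde f,\qquad\fq=\Fl_\ell(\tilde u,u).
\]
At $\ell(t)$, the functions $u,\tilde u$ and their gradients are $O(e^{-|t|/3})$. The number $\fq$ depends only on $s$ and is continuous at $s=\frac12$.

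\begin{lem}\label{lem:q}
We have $\langle\tilde f,\Phi_s*f\rangle=\kappa_0\fq$ and $|\fq|\asymp1$.
\end{lem}
\begin{proof}
Let $w$ be on the far side of $\ell$ and $\tilde w$ on the near side. Green's formula on the far half-plane gives
\[
\Fl_\ell\big(g_{s'}(\tilde w,\cdot),g_{s'}(w,\cdot)\big)=g_{s'}(\tilde w,w)
\]
for $\re s'>\frac12$, and hence for $\re s'>0$ by analytic continuation. Take $s'=1-s$ and integrate against $\tilde f(\tilde w)f(w)$. The function $g_s*f$ vanishes near $\ell$ and on the support of $\tilde f$, and $g_s*\tilde f$ vanishes near $\ell$. So \eqref{eq:Phi} gives $\kappa_0^2\fq=\kappa_0\langle\tilde f,\Phi_s*f\rangle$.

It remains to show that $\fq\ne0$ at $s=\frac12$. Normalize $\cP$ at $\ell(0)$. Divide the identity $g*f=\chi_\ell g(\ell(0),\cdot)$ by $g(\ell(0),\cdot)$, and approach a boundary point $\zeta'$ other than the ends of $\ell$. By dominated convergence, $\int f\,\cP(\cdot,\zeta')^{1/2}$ is $1$ on the far arc and $0$ on the near arc. Thus $u$ is the integral of $\cP(\cdot,\zeta')^{1/2}$ over the far arc. Hence $u>0$ and $\partial_{\mathbf n}u>0$ on $\ell$, and by symmetry $\fq=2\int_\ell u\,\partial_{\mathbf n}u>0$.
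\end{proof}

\begin{lem}\label{lem:edge}
After shrinking $\cG$ again, $\kappa\preceq e^{-c\rho}\delta$ on $\cG$.
\end{lem}
\begin{proof}
We apply Lemma~\ref{lem:tail} with the uniform measure and
\[
S=|\fq\,\kappa(\kappa-\kappa_0)|,\qquad\epsilon=N^Ce^{-c\rho}\delta(\delta+|\kappa_0|).
\]
Condition (C) follows from Lemma~\ref{lem:lip}.

1. Let $\mathcal O(\varphi,m)=\iint\tilde f(\tilde w)K_i(\tilde w,w)f(w)\,d\tilde w\,dw$. Under the law of $(i,x_0,\zeta)$, the tangent vector of $\pi_i\circ\ell$ at time $0$ has the Liouville distribution on $Y$. Averaging $K_i$ at two points in fixed position relative to $\ell$ therefore gives a radial kernel $\bar K$. We have $\bar K(0)=\kappa$, and $(\Delta-z)\bar K$ is uniformly negligible. Solutions of the homogeneous radial equation decay at least like $e^{-d/3}$. So variation of constants shows that $\bar K-\kappa\Phi_s$ is uniformly negligible. By Lemma~\ref{lem:q}, the average of $\mathcal O$ is $\kappa\kappa_0\fq$ up to a negligible error. Hence $S$ is at most the average of $|\mathcal O-\kappa^2\fq|$, up to a negligible error.

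Call a move \emph{clean} if (T4) also holds with $\Gamma_i$ in place of $\Gamma_j$. For a sufficiently large absolute constant $C_1$, set
\[
\xi(\varphi,m)=N\,\mathbf 1_{\rm clean}\,\big(|\mathcal O-\kappa^2\fq|-N^{C_1}\delta\,\Xi_{i,\ell}\big)_+ .
\]
The measure $\nu$ gives the same mass to $(i,j)$ and $(j,i)$. So by Lemma~\ref{lem:count} and \eqref{eq:few}, the closed moves that are not both typical and clean have mass $O(e^{-R_0})$. By Markov's inequality, outside a negligible set of $(i,x_0,\zeta)$ the typical clean moves have mass $\gtrsim1$. With Lemma~\ref{lem:diag}, this proves (A). It also shows that in (B) we may assume $m$ is typical for both $\varphi$ and $\varphi^m$, and clean for $\varphi^m$.

2. Let $F$ and $\tilde F$ be the push-forwards by $\pi_i'$ of $f^\flat$ and $\tilde f^\flat=\tilde f\mathbf 1_{B(o,R_0)}$. Since $m$ is clean for $\varphi^m$, the curve $c_1'$ has an embedded collar, and $\tilde F$ lives in its near half. By the reflected form of \eqref{eq:oneside}, $P'\tilde F$ is negligible in $C^1$ on the cuts and on the support of $F$. So, up to negligible errors, \eqref{eq:green} gives
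\[
\mathcal O(\varphi^m,m)=\langle\tilde F,G'F\rangle=\langle\tilde F,GF\rangle-\cB(G'\tilde F,GF).
\]
The first term is negligible by (T5). The function $GF$ is negligible on both sides of $c_1$, by \eqref{eq:GF}. The function $G'\tilde F$ is negligible on $c_2'$, by (T5) for $\varphi^m$. Only the far side of $c_2$ remains. Hence, up to a negligible error,
\[
\mathcal O(\varphi^m,m)=\Fl(\tilde U,U),\qquad U=\int K_j(\cdot,w)f^\flat(w)\,dw,\quad\tilde U=\int K'_i(\cdot,w)\tilde f^\flat(w)\,dw.
\]

3. Both $U$ and $\tilde U$ are $\preceq\delta$ in $C^1$. Near $a(t)$ with $\rho/2\le|t|\le L_\gamma/2$, we have $U\preceq e^{-c\rho}\delta$ in $C^1$. Indeed, \eqref{eq:far} applies to the part of $f$ in $B(\ell(0),\rho/4)$ because the collar is embedded, and the rest of $f$ has $L^1$ norm $\preceq e^{-\rho/8}$.

Near $a(t)$ with $|t|\le\rho/2$, we have in $C^1$
\[
U-\kappa u\preceq\Xi_{j,\ell}(\varphi)+e^{-c\rho}\delta,\qquad\tilde U-\kappa'\tilde u\preceq\Xi_{i,\ell}(\varphi^m)+e^{-c\rho}\delta.
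\]
On this range $a$ is negligibly close to $\ell$ in $C^1$. Using Lemma~\ref{lem:lip} to replace $\kappa$ by $\kappa'$, we obtain
\[
\mathcal O(\varphi^m,m)-\kappa'^2\fq\preceq\delta\big(\Xi_{i,\ell}(\varphi^m)+\Xi_{j,\ell}(\varphi)+e^{-c\rho}\delta\big).
\]
The first term on the right is removed in the definition of $\xi$. The second is averaged over $j$ by Lemmas~\ref{lem:count}(a) and~\ref{lem:diag}. This proves (B).

4. Lemma~\ref{lem:tail} now gives $\kappa(\kappa-\kappa_0)\preceq e^{-c\rho}\delta(\delta+|\kappa_0|)$. If $|\sigma|\ge\delta_0^{3/2}$, then $|\kappa_0|\ge2\delta\ge2|\kappa|$, and we may divide by $\kappa-\kappa_0$. Otherwise $|\kappa_0|\le e^{-\rho}\delta$, and we get $\kappa^2\preceq e^{-c\rho}\delta^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:improve}]
Shrink $\cG$ as in Lemma~\ref{lem:diag} and, if $|\sigma|\le1/N$, as in Lemma~\ref{lem:edge}. If $|\sigma|>1/N$, use the first bound in \eqref{eq:near} instead. In both cases $\kappa\preceq e^{-c\rho}\delta$ on $\cG$.

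On $B(o,2\rho)^2$ we have $\Phi_s\preceq1+e^{C\rho}|\sigma|$, by Lemma~\ref{lem:feyn}. So by \eqref{eq:near}, the hypothesis of Lemma~\ref{lem:point}(iii) holds with $\delta_1\preceq e^{-c\rho}\delta$. Apply that lemma to all $i,i'$ and to all $x,y$ in an $n^{-3}$-net of $\cF$. Outside a set of measure $n^C\fp$ we get $\|K\|_\infty\le N^{C-cB_1}\delta$. This is at most $\delta/20$, since $B_1$ is large.
\end{proof}

\section{Proof of Proposition \ref{prop:cover}}\label{s:cover}

In this section $C_X$ and $c_X$ denote positive constants depending on $X$.

\subsection{Fixed point statistics}
Let $Z$ be either $\fix(\beta)^2$ with $\beta\ne1$, or the number of common fixed points of two non-commuting elements. Let $q$ be at least eight times the word length of each element involved. We quote three results.
\begin{itemize}
\item By \cite[Lemmas 5.1 and 5.2]{KT}, which extend \cite[\S4]{MPvH}, there are polynomials $Q,Q_0$ of degree at most $C_Xq$, independent of $n$, such that for $n\ge(C_Xq)^{C_X}$,
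\[
\Big|\bbE Z-\frac{Q(1/n)}{Q_0(1/n)}\Big|\le(C_Xq)^{C_Xq}n^{-q},\qquad C_X^{-1}\le Q_0(1/n)\le C_X.
\]
In the second case $Q(0)=0$.
\item If $\beta\ne1$ is not a proper power, then $\bbE\fix(\beta)^2\to2$ as $n\to\infty$; see \cite{PZ} and \cite[Proposition 3.1]{Na}.
\item By \cite[Lemma 2.1]{MPvH}, a real polynomial $V$ of degree at most $d$ satisfies $|V^{(k)}|\lesssim_kd^{4k}\sup_{n\ge d^2}|V(1/n)|$ on $[0,\frac1{2d^2}]$.
\end{itemize}
Since $0\le Z\le n^2$, we can apply the third result to $t^2Q(t)$ and to $Q_0(t)$, with $d=(C_Xq)^{C_X}$. We conclude that for $q\le(\log n)^4$,
\begin{equation}\label{eq:EZ}
\bbE Z=Z_\infty+O\big((\log n)^{C_X}/n\big),\qquad0\le Z_\infty\le(\log n)^{C_X}.
\end{equation}
Here $Z_\infty=2$ for a non-power, and $Z_\infty=0$ for common fixed points.

Let $\mathsf M=\frac12+\frac1{8\mathsf g}\sum_\alpha\alpha$ be the lazy random walk on the standard generators and their inverses. Its spectral radius on $\ell^2(\Gamma)$ is less than $1$, since $\Gamma$ is not amenable. By \cite[Theorem 1.8]{MPvH}, the probability that the walk is at a proper power at time $t$ decays exponentially, at least at the rate given by this radius. So for large $t$, the walk is at the identity or at a proper power with probability at most $e^{-c_Xt}$.

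\subsection{Proof of Proposition \ref{prop:cover}}
1. We define $\Omega_0$ by three conditions.

First, no two non-commuting elements with $|\beta|\le4D+2\operatorname{diam}\cF$ have a common fixed point. By \eqref{eq:EZ}, this fails with probability at most $n^{-1+o(1)}e^{8D}$. When it holds, the loops of length at most $4D$ at any point lie in a cyclic group. There are then $O(D)$ of them, so $\varphi$ is tame.

Second, (a) holds with an extra factor $\frac12$. Since $\fix\le\fix^2$, Markov's inequality at integer values of $t$ shows that this fails with probability at most $n^{-1/2+o(1)}$.

Third, let $\mathsf M$ act on $\ell^2([n]^2)$ through the diagonal action. It is non-negative and fixes the indicators of the diagonal and of its complement. Let $\theta$ be its norm on the orthogonal complement $V$ of these two vectors. As in \cite{BS}, we take a trace. For $t=\lceil C_X\log n\rceil$, \eqref{eq:EZ} gives
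\[
2+\bbE\theta^t\le\bbE\operatorname{tr}\mathsf M^t\le2+n^{-1+o(1)}+n^2e^{-c_Xt}\le2+n^{-1+o(1)}.
\]
Our third condition is $\theta^t\le n^{-1/2}$. It fails with probability at most $n^{-1/2+o(1)}$, and it implies $\theta\le1-c_X$. Thus $\bbP(\Omega_0)\ge1-n^{-2/5}$.

2. Let $\varphi\in\Omega$, and choose a nearest $\varphi_0\in\Omega_0$. Let $\mathcal S$ be the set of sheets on which they differ for some generator or its inverse. Then $|\mathcal S|\le(\log n)^{13}$. For $|\beta|\le2L$, the number $\fix(\beta)$ changes by $O(L|\mathcal S|)$. This proves (a).

3. Let $\mathcal E$ and $\mathcal E_0$ be the Dirichlet forms of $\mathsf M$ on $[n]^2$ for $\varphi$ and $\varphi_0$. Let $\mathcal S^*$ be the set of pairs with a coordinate in $\mathcal S$. An edge on which the two actions differ has both ends in $\mathcal S^*$. So for $f\in V$,
\[
\|f\|^2\lesssim\mathcal E_0(f)\lesssim\mathcal E(f)+\|\mathbf 1_{\mathcal S^*}f\|^2.
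\]
Choose $t\asymp\log n$ such that all words of length at most $t$ have $|\beta|\le2D$. By \eqref{eq:tame} and non-amenability, the $t$-step transition probabilities of $\varphi$ on $[n]$ are at most $n^{-c_X}$. Cauchy--Schwarz then gives $\|\mathbf 1_{\mathcal S^*}\mathsf M^tf\|^2\le2|\mathcal S|n^{-c_X}\|f\|^2$. Also $\|f-\mathsf M^tf\|^2\le t\,\mathcal E(f)$. Combining these bounds, we get $\|f\|^2\lesssim\mathcal E(f)\log n$.

So the Schreier graphs of $\varphi$ on points and on distinct pairs are connected, with spectral gap $\gtrsim1/\log n$. The first nonzero eigenvalue of a finite cover of $X$ is at least $c_X$ times the gap of its Schreier graph \cite{Br,Bu}. This proves (b), and the same bound for the surface $Y_2=(\Gamma_i\cap\Gamma_j)\backslash\bbH$, whose area is $\asymp n^2$.

4. Let $\phi_x,\phi_y$ be the indicators in $Y_2$ of balls of a small fixed radius $r$ around the images of $x$ and $y$. Let $\mathsf B_t$ be convolution with the indicator of the ball of radius $t$. By \eqref{eq:Phi} and Step 3, its norm on functions of mean zero is $O(t^2e^{(1-c_X/\log n)t})$. For $t\ge L/5$ this is $o(e^t/n^2)$, so $\langle\phi_x,\mathsf B_t\phi_y\rangle\asymp e^t/n^2$. Up to constants, the count in (c) lies between the values of this pairing at $t-2r$ and $t+2r$. This proves (c). \qed

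\begin{thebibliography}{CGTvH24}

\bibitem[BHY19]{BHY} R. Bauerschmidt, J. Huang and H.-T. Yau, \emph{Local Kesten--McKay law for random regular graphs}, Comm. Math. Phys. \textbf{369} (2019).

\bibitem[BKY17]{BKY} R. Bauerschmidt, A. Knowles and H.-T. Yau, \emph{Local semicircle law for random regular graphs}, Comm. Pure Appl. Math. \textbf{70} (2017).

\bibitem[Bo16]{Bo} D. Borthwick, \emph{Spectral theory of infinite-area hyperbolic surfaces}, 2nd ed., Birkh\"auser, 2016.

\bibitem[BS87]{BS} A. Broder and E. Shamir, \emph{On the second eigenvalue of random regular graphs}, Proc. 28th FOCS, 1987.

\bibitem[Br86]{Br} R. Brooks, \emph{The spectral geometry of a tower of coverings}, J. Differential Geom. \textbf{23} (1986).

\bibitem[Bu88]{Bu} M. Burger, \emph{Spectre du laplacien, graphes et topologie de Fell}, Comment. Math. Helv. \textbf{63} (1988).

\bibitem[Ch07]{Ch} S. Chatterjee, \emph{Stein's method for concentration inequalities}, Probab. Theory Related Fields \textbf{138} (2007).

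\bibitem[CGTvH24]{CGTvH} C.-F. Chen, J. Garza-Vargas, J. Tropp and R. van Handel, \emph{A new approach to strong convergence}, arXiv:2405.16026.

\bibitem[DLMF]{DLMF} \emph{NIST Digital Library of Mathematical Functions}.

\bibitem[GLST21]{GLMST} C. Gilmore, E. Le Masson, T. Sahlsten and J. Thomas, \emph{Short geodesic loops and $L^p$ norms of eigenfunctions on large genus random surfaces}, Geom. Funct. Anal. \textbf{31} (2021).

\bibitem[HMT25]{HMT} W. Hide, D. Macera and J. Thomas, \emph{Spectral gap with polynomial rate for random covering surfaces}, preprint, 2025.

\bibitem[HKPS16]{HKPS} E. Hijano, P. Kraus, E. Perlmutter and R. Snively, \emph{Witten diagrams revisited: the AdS geometry of conformal blocks}, J. High Energy Phys. (2016).

\bibitem[H\"o68]{Ho} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. \textbf{121} (1968).

\bibitem[HX26]{HX} J. Huang and R. Xu, \emph{Local law and eigenvector delocalization for random lifts}, arXiv:2610.37463.

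\bibitem[HY24]{HY} J. Huang and H.-T. Yau, \emph{Spectrum of random $d$-regular graphs up to the edge}, Comm. Pure Appl. Math. \textbf{77} (2024).

\bibitem[KT26]{KT} E. Kim and Z. Tao, \emph{Polynomial bounds for eigenfunctions and eigenvalues on random covers of hyperbolic surfaces}, arXiv:2603.01127.

\bibitem[MP23]{MP} M. Magee and D. Puder, \emph{The asymptotic statistics of random covering surfaces}, Forum Math. Pi \textbf{11} (2023).

\bibitem[MPvH25]{MPvH} M. Magee, D. Puder and R. van Handel, \emph{Strong convergence of uniformly random permutation representations of surface groups}, arXiv:2504.08988.

\bibitem[Mc81]{Mc} B. McKay, \emph{Subgraphs of random graphs with specified degrees}, Congr. Numer. \textbf{33} (1981).

\bibitem[Mo22]{Mo} L. Monk, \emph{Benjamini--Schramm convergence and spectra of random hyperbolic surfaces of high genus}, Anal. PDE \textbf{15} (2022).

\bibitem[Na22]{Na} F. Naud, \emph{Random covers of compact surfaces and smooth linear spectral statistics}, arXiv:2209.07941.

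\bibitem[PZ22]{PZ} D. Puder and T. Zimhoni, \emph{Local statistics of random permutations from free products}, arXiv:2203.12250.

\end{thebibliography}

\end{document}
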